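\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand\la{\lambda}
\newcommand\al{\alpha}
\newcommand\ta{\theta}
\newcommand\ep{\varepsilon}
\newcommand\om{\omega}
\newcommand\hchi{\hat{\chi}}
\newcommand\orho{\overline{\rho}}

\title{Kronecker coefficients of partitions\\ with short hooks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Kronecker coefficient of three partitions of $n$ is positive as soon as the product of their largest hook lengths is at most $cn^2$, and we give its asymptotic value. This condition is sharp up to the constant $c$. On the way we prove the conjecture of Moore and Russell on the characters of the symmetric group.
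\end{abstract}

\section{Introduction}

Let $\la,\mu,\nu$ be partitions of $n$ and $\chi^\la,\chi^\mu,\chi^\nu$ the corresponding irreducible characters of the symmetric group $S_n$. The Kronecker coefficient
\[g(\la,\mu,\nu)=\frac{1}{n!}\sum_{\sigma\in S_n}\chi^\la(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma)\]
is the multiplicity of $\chi^\nu$ in $\chi^\la\chi^\mu$. The identity contributes $\dim\la\,\dim\mu\,\dim\nu/n!$ to this sum, and the other terms have both signs. Two basic problems are to decide when $g(\la,\mu,\nu)$ is positive, and to find its size. In this paper we solve both for partitions with no very long row or column.

In general the first problem is NP-hard~\cite{IMW}. Positivity has been proved for special families: for $g(\la,\la,\la)$ with $\la$ self-conjugate~\cite{BB}, and for many constituents of the tensor square of the staircase~\cite{PPV,Ik,LS}. As for the size, Biane~\cite{Bi} described the shape of a typical constituent of $\chi^\la\chi^\mu$. Pak, Panova and Yeliussizov~\cite{PPY} studied the largest coefficient, which is $\sqrt{n!}\,e^{-O(\sqrt n)}$. Their averaging argument leaves open whether this order is reached by every triple of partitions with dimensions $\sqrt{n!}\,e^{-O(\sqrt n)}$. When $\la$ is a staircase or a square, Pak and Panova conjectured that $g(\la,\la,\la)=\sqrt{n!}\,e^{-O(n)}$, see~\cite{PP}. The lower bounds known to us for these two families are not even exponential in $n$.

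Denote by $h_\la$ the largest hook length of $\la$. We prove that there is an absolute constant $c>0$ such that
\[h_\la h_\mu h_\nu\le c\,n^2\quad\textrm{implies}\quad g(\la,\mu,\nu)>0.\]
This is false for any $c>1$. In the same range we expand $\log g(\la,\mu,\nu)$ in a convergent series. For balanced partitions, i.e.\ when the three hook lengths are $O(\sqrt n)$, it gives
\[g(\la,\mu,\nu)=\frac{\dim\la\,\dim\mu\,\dim\nu}{n!}\,
\exp\Big(\frac{\sqrt n}{2}\,x_\la x_\mu x_\nu+Q+O(n^{-1/2})\Big).\]
Here $x_\la$ is the normalized third moment of the transition measure of $\la$, and $Q$ is an explicit bounded term. This settles the two questions above. It also shows that the Kronecker coefficients of almost all triples are positive.

The first obstacle is to bound characters on long permutations. Let $\|\sigma\|$ be the least number of transpositions with product $\sigma$. Moore and Russell~\cite{MR} conjectured that $|\chi^\la(\sigma)|/\dim\la\le (A/\sqrt n)^{\|\sigma\|}$ for balanced $\la$ and all $\sigma$. Improving on~\cite{RS}, F\'eray and \'Sniady~\cite{FS} obtained the bound $(A\max(h_\la,\|\sigma\|)/n)^{\|\sigma\|}$, which gives the conjecture for $\|\sigma\|=O(\sqrt n)$. Further progress on long permutations was made in~\cite{LM,TT}. We prove
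\[\frac{|\chi^\la(\sigma)|}{\dim\la}\le\Big(\frac{41\,h_\la}{n}\Big)^{\|\sigma\|}\]
for all $\la$ and all $\sigma$.

Our method has some resemblance to that of Lassalle~\cite{La}. He leaves the group algebra, views the central characters $\ta^\la_\rho$ as the coefficients of the single symmetric function $H_\la s_\la$, and follows the effect on power sums of adding one box to $\la$. His first two relations create a cycle or lengthen a cycle. The next ones also cut and merge cycles. We use a way of adding boxes in which only the first two moves occur. It comes from the formula of Knop and Sahi~\cite{KS}, from which Haglund and Wilson~\cite{HW} have already derived power sum expansions. Then the cycles behave as a dilute gas of disjoint trees, to which a classical argument of statistical mechanics applies. Like Lassalle's, this method extends to Jack polynomials.

Sections 2 and 3 fix the notation and express the first central characters through the transition measure. Section 4 gives the expansion in trees and outlines the method. Section 5 applies it to one character, and Section 6 to a product of characters. Kronecker coefficients are treated in Section 7 and Jack polynomials in Section 8. A standard lemma is proved in an Appendix.

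\section{Generalities and notation}

Our reference for partitions and symmetric functions is~\cite{Ma}.

\subsection{Partitions}

A partition $\la\vdash n$ is identified with its set of boxes $(i,j)$, $1\le j\le\la_i$. We write $l(\la)$ for its length and $\la'$ for its conjugate. A box $s=(i,j)$ has arm $a(s)=\la_i-j$, leg $l(s)=\la'_j-i$ and hook length $h(s)=a(s)+l(s)+1$. We put
\[H_\la=\prod_{s\in\la}h(s),\qquad h_\la=\la_1+\la'_1-1.\]
Since $n\le\la_1\la'_1$, we have $\sqrt n\le h_\la\le n$.

The letter $\rho$ is kept for cycle types. If $\rho\vdash n$ has $m_k$ parts equal to $k$, we put
\[z_\rho=\prod_{k\ge1}k^{m_k}m_k!,\qquad \|\rho\|=\sum_{k\ge2}(k-1)m_k,\]
so that $\|\sigma\|=\|\rho\|$ when $\sigma$ has type $\rho$. We write $\orho$ for $\rho$ without its parts $1$. For $0\le K\le n$ the falling factorial $(n)_K=n!/(n-K)!$ satisfies
\begin{equation}\label{fall}
(n)_K\ge (n!)^{K/n}\ge (n/e)^K.
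\end{equation}

\subsection{Characters}

The normalized character is $\hchi^\la=\chi^\la/\dim\la$, where $\dim\la=n!/H_\la$. The class of type $\rho$ has $n!/z_\rho=(n)_{|\orho|}/z_{\orho}$ elements. Their sum acts in the representation $\la$ by the central character
\begin{equation}\label{central}
\ta^\la_\rho=\frac{(n)_{|\orho|}}{z_{\orho}}\,\hchi^\la_\rho.
\end{equation}
In terms of Schur functions and power sums, the Frobenius formula reads
\begin{equation}\label{frob}
H_\la s_\la=\sum_{\rho\vdash n}\ta^\la_\rho\,p_\rho.
\end{equation}
We shall also need the classical identity
\begin{equation}\label{jucys}
\sum_{\sigma\in S_n}u^{\|\sigma\|}=\prod_{i=1}^{n-1}(1+iu).
\end{equation}

\section{The transition measure}

Let $\la^{(i)}$ be obtained by adding a box to the row $i$ of $\la$, when this is possible. The transition measure of $\la$, due to Kerov~\cite{Ke}, gives the mass $H_\la/H_{\la^{(i)}}$ to the point $\la_i-i+1$. It has mean $0$ and variance $n$. Let $A_\la$ be the alphabet of the contents $j-i$ of the boxes of $\la$. By~\cite[(3.5)--(3.6)]{La} the next two moments are
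\[M_3=2p_1(A_\la),\qquad M_4=3p_2(A_\la)+\binom{n+1}{2}.\]
We normalize them as
\[x_\la=\frac{M_3}{n^{3/2}},\qquad y_\la=\frac{M_4}{n^2}-2.\]
The contents being at most $h_\la$ in absolute value, we have
\begin{equation}\label{xy}
|x_\la|\le 2h_\la/\sqrt n,\qquad |y_\la|\le 3h_\la^2/n.
\end{equation}

The class expansions of $p_1$, $p_2$ and $p_1^2$ in the Jucys-Murphy elements~\cite[Sections 5 and 6]{La} give, omitting the parts $1$ in the subscripts,
\[p_1(A_\la)=\ta^\la_2,\qquad p_2(A_\la)=\ta^\la_3+\binom n2,\qquad
p_1(A_\la)^2=2\ta^\la_{22}+3\ta^\la_3+\binom n2.\]
Hence for $n\ge4$,
\begin{equation}\label{small}
2\ta^\la_2=n^{3/2}x_\la,\qquad 3\ta^\la_3=n^2y_\la+n,\qquad
8\ta^\la_{22}=n^3x_\la^2-n^2(4y_\la+2)-2n.
\end{equation}

\section{Tools and method}

\subsection{Adding the boxes one by one}

We order the boxes of $\la$ column by column from left to right, each column being read by decreasing row index. We say that $s=(i,j)$ \textit{attacks} the boxes $(i',j)$ with $i'>i$ and, if $j>1$, the boxes $(i',j-1)$ with $i'<i$. If $j>1$ we put $s^-=(i,j-1)$. All these boxes precede $s$.

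A filling $T:\la\to\{1,2,\ldots\}$ is \textit{admissible} if $T(s)\ne T(s')$ whenever $s$ attacks $s'$. A box $s$ outside the first column is \textit{critical} if $T(s)=T(s^-)$. The following is the case $\al=1$ of the formula of Knop and Sahi~\cite[Theorem 5.1]{KS} for Jack polynomials.

\begin{theo}\label{KS}
In the variables $X_1,X_2,\ldots$ we have
\[H_\la s_\la=\sum_{T\ \mathrm{admissible}}\ \prod_{s\ \mathrm{critical}}\big(h(s)+1\big)\,\prod_{s\in\la}X_{T(s)}.\]
\end{theo}

Define
\[w(s,s')=\begin{cases}-1&\textrm{if $s$ attacks $s'$},\\ h(s)&\textrm{if } s'=s^-,\\ 0&\textrm{otherwise}.\end{cases}\]
For any nonempty set $B$ of boxes, with first box $\min B$, put
\[w_\la(B)=\prod_{s\in B,\ s\ne\min B}\ \sum_{s'\in B}w(s,s').\]
In particular $w_\la(B)=1$ if $B$ has one element.

\begin{prop}\label{forest}
For any $\rho\vdash n$ we have
\[\ta^\la_\rho=\sum_{\mathcal B}\prod_{B\in\mathcal B}w_\la(B),\]
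summed over the set partitions $\mathcal B$ of the boxes of $\la$ whose block sizes are the parts of $\rho$.
\end{prop}
\begin{proof}
For an arbitrary filling $T$ consider
\[\Pi(T)=\prod_{s\in\la}\Big(1+\sum_{s'}w(s,s')\,\delta_{T(s),T(s')}\Big).\]
If $T$ is admissible, the factor of $s$ is $h(s)+1$ when $s$ is critical, and $1$ otherwise.

If $T$ is not admissible, let $s=(i,j)$ be the first box which attacks a box with the same entry. Consider the boxes attacked by $s$, together with $s^-$ if it exists. They are the $(i',j)$ with $i'>i$ and the $(i'',j-1)$ with $i''\le i$. They precede $s$, and among any two of them one attacks the other. By the choice of $s$ their entries are distinct. So exactly one of them has the entry $T(s)$, and it is not $s^-$. The factor of $s$ is $1-1=0$.

Thus Theorem~\ref{KS} may be written $H_\la s_\la=\sum_T\Pi(T)\prod_sX_{T(s)}$, summed over all fillings. Let us expand $\Pi(T)$. Each box $s$ either stays alone, or is attached to one earlier box $s'$ with the weight $w(s,s')$. The resulting graph is a forest, and $T$ must be constant on its components. Summing over $T$ gives a factor $p_{|B|}$ for each component $B$. In such a component the first box is attached to nothing, and every other box is attached to a box of $B$. These choices have total weight $w_\la(B)$. It remains to compare with \eqref{frob}.
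\end{proof}

\noindent\textit{Example:} For $\la=(2,2)$, number the boxes $1,2,3,4$ in our order. The nonzero weights are $w(2,1)=w(3,2)=w(4,3)=-1$, $w(3,1)=1$ and $w(4,2)=2$. We recover $12s_{22}=p_1^4+3p_2^2-4p_3p_1$.

\subsection{Size of the weights}

The next estimate is the usual count of trees in a graph of bounded degree, as in Sokal's work on chromatic polynomials~\cite{So}.

\begin{prop}\label{trees}
For any box $s$ and any $k\ge2$ we have
\[\sum_{B\ni s,\ |B|=k}|w_\la(B)|\le\frac{(4eh_\la)^{k-1}}{k},\qquad
\sum_{|B|=k}|w_\la(B)|\le\frac{n\,(4eh_\la)^{k-1}}{k^2}.\]
\end{prop}
\begin{proof}
Put $u(s,s')=|w(s,s')|+|w(s',s)|$. A box attacks at most $\la'_1-1$ boxes and is attacked by at most $\la'_1-1$ boxes. It has at most two neighbours in its row, each contributing at most $h_\la$. Therefore
\begin{equation}\label{degree}
\sum_{s'}u(s,s')\le4h_\la.
\end{equation}

Distinct terms in the expansion of $w_\la(B)$ correspond to distinct trees with vertex set $B$. So $|w_\la(B)|$ is at most the sum, over all such trees, of the product of $u$ along the edges. If $s\in B$ and $|B|=k$, there are $(k-1)!$ bijections $\phi:\{1,\ldots,k\}\to B$ with $\phi(1)=s$. Hence
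\[(k-1)!\sum_{B\ni s,\ |B|=k}|w_\la(B)|\le\sum_\tau\sum_\phi\prod_{\{i,j\}\in\tau}u(\phi(i),\phi(j)),\]
where $\tau$ runs over the $k^{k-2}$ trees on $\{1,\ldots,k\}$, and $\phi$ over all maps to $\la$ with $\phi(1)=s$. Removing the leaves one by one and using \eqref{degree}, the sum over $\phi$ is at most $(4h_\la)^{k-1}$. The first inequality follows from $k^k/k!\le e^{k-1}$. Summing it over $s$ counts each $B$ exactly $k$ times, which gives the second one.
\end{proof}

\subsection{Our method}

To bound one character it is enough to forget, in Proposition~\ref{forest}, that the blocks are disjoint. A Kronecker coefficient needs more, because it may be exponentially smaller than the terms of the sum which defines it. We proceed as follows.

\noindent\textit{First step:} We give the weight $t^{\|\sigma\|}$ to each permutation. The character sum becomes a polynomial $S(t)$ with $S(0)=1$.

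\noindent\textit{Second step:} We replace the falling factorials coming from \eqref{central} by powers. By Proposition~\ref{forest} the result is a sum over families of disjoint sets. Adding one box at a time, we show that it does not vanish.

\noindent\textit{Third step:} We restore the falling factorials by an Euler integral, and deduce that $S(t)$ has no zero in a large disc.

\noindent\textit{Final step:} Then $S(1)>0$, and $\log S(1)$ is the sum of a Taylor series whose first terms are given by \eqref{small}. This use of a zero-free disc is familiar from the work of Barvinok~\cite{Ba}.

\section{One character}

\begin{theo}\label{char}
For any $\la\vdash n$ and any $\sigma\in S_n$ we have
\[|\hchi^\la(\sigma)|\le\Big(\frac{41\,h_\la}{n}\Big)^{\|\sigma\|}.\]
\end{theo}
\begin{proof}
Let $\rho$ be the type of $\sigma$. A set partition is determined by its blocks of size at least $2$. So Propositions~\ref{forest} and~\ref{trees} give
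\[|\ta^\la_\rho|\le\prod_{k\ge2}\frac1{m_k!}\Big(\frac{n\,(4eh_\la)^{k-1}}{k^2}\Big)^{m_k}.\]
By \eqref{central} and \eqref{fall} we get
\[|\hchi^\la_\rho|\le z_{\orho}\,\Big(\frac en\Big)^{|\orho|}\,|\ta^\la_\rho|
\le\prod_{k\ge2}\left(\frac ek\Big(\frac{4e^2h_\la}{n}\Big)^{k-1}\right)^{m_k}.\]
Finally $e/k\le(e/2)^{k-1}$ for $k\ge2$, and $2e^3<41$.
\end{proof}

For $h_\la=O(\sqrt n)$ this is the conjecture of Moore and Russell.

\section{Products of characters}

Fix an integer $r\ge2$ and put $d=r-1$. Given partitions $\la^1,\ldots,\la^r$ of $n$, define
\[S(t)=\sum_{\sigma\in S_n}t^{\|\sigma\|}\prod_{i=1}^r\hchi^{\la^i}(\sigma),\qquad
\eta=\frac{h_{\la^1}\cdots h_{\la^r}}{n^{d}}.\]
In this section $t$ is a complex number and $\ep=\eta|t|$. The letter $C$ denotes constants which depend only on $r$ and may change from line to line. We say that $\ep$ is \textit{small} if it is less than a suitable positive constant depending only on $r$.

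Theorem~\ref{char} and \eqref{jucys}, written for $u=41^r\ep/n$, give
\begin{equation}\label{crude}
|S(t)-1|\le\exp(41^r\ep n/2)-1.
\end{equation}

\subsection{Generating function}

Consider the polynomial $Z(v)=\sum_{K=0}^nZ_Kv^K$ with coefficients
\[Z_K=n^{-dK}\sum_{\rho\vdash n,\ |\orho|=K}t^{\|\rho\|}\,z_{\orho}^{\,d}\,\prod_{i=1}^r\ta^{\la^i}_\rho.\]
Grouping the permutations by type and using \eqref{central}, we have
\begin{equation}\label{SZ}
S(t)=\sum_{K=0}^nZ_K\Big(\frac{n^K}{(n)_K}\Big)^d.
\end{equation}

\begin{prop}\label{gas}
Put $V=15^d$ and assume $\ep$ small.

(i) On the disc $|v|\le V$ we have $Z=e^\Phi$, with $\Phi$ holomorphic and $|\Phi|\le C\ep n$.

(ii) For any complex $v$ we have $|Z(v)|\le e^{C\ep n}\,(1+|v/V|^n)$.
\end{prop}
\begin{proof}
Let $E$ be the disjoint union of the $r$ diagrams. Call \textit{polymer} a subset $P=B_1\cup\cdots\cup B_r$ of $E$, where the $B_i\subset\la^i$ have the same size $k\ge2$. Give it the weight
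\[\zeta(P)=k^d\,t^{k-1}\Big(\frac{v}{n^d}\Big)^k\prod_{i=1}^rw_{\la^i}(B_i),\]
and give the weight $0$ to the other subsets of $E$.

We expand each $\ta^{\la^i}_\rho$ by Proposition~\ref{forest}. Given $r$ set partitions of type $\rho$, there are $\prod_{k\ge2}m_k!^{\,d}$ ways to assemble their blocks of size at least $2$ into polymers. Since $z_{\orho}^{\,d}=\prod_{k\ge2}k^{dm_k}m_k!^{\,d}$, we obtain
\[Z(v)=\sum_{\mathcal P}\prod_{P\in\mathcal P}\zeta(P),\]
summed over the sets $\mathcal P$ of pairwise disjoint polymers.

Let $|v|\le V$ and $s\in E$. We apply the first inequality of Proposition~\ref{trees} in the diagram containing $s$, and the second one in the $d$ others. This gives
\[\sum_{P\ni s}2^{|P|}|\zeta(P)|\le2^rV\sum_{k\ge2}\big((8e)^rV\ep\big)^{k-1}\le C\ep\le\frac12.\]
So the Lemma of the Appendix applies. Adding the boxes of $E$ one at a time, it writes $Z(v)$ as a product of $rn$ holomorphic factors, each within $C\ep$ of $1$. The sum of their principal logarithms is the function $\Phi$ of (i).

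The same Lemma, applied to the weights $|\zeta(P)|$ with $v=V$, gives $\sum_K|Z_K|V^K\le e^{C\ep n}$. This implies (ii), because $Z$ has degree at most $n$.
\end{proof}

\subsection{An Euler integral}

Consider the probability density
\[f(\xi)=\frac{n^{n+1}}{n!}\,\xi^ne^{-n\xi}\qquad(\xi>0).\]
For $\mathrm{Re}\,\om>0$ and $0\le K\le n$, Euler's integral gives
\begin{equation}\label{euler}
\frac{n^K}{(n)_K}=\om^{n+1}\int_0^\infty(\om\xi)^{-K}e^{n(1-\om)\xi}f(\xi)\,d\xi.
\end{equation}
We shall use three elementary properties of $f$:
\begin{gather}
f(\xi)\le\sqrt n\,e^{-n(\xi-1)^2/4}\qquad(0<\xi\le2),\label{f1}\\
\int_0^\infty e^{bn\xi}f(\xi)\,d\xi=(1-b)^{-n-1}\qquad(b<1),\label{f2}\\
\int_{|\xi-1|>1/2}f(\xi)\,d\xi\le2e^{-n/11}.\label{f3}
\end{gather}
The first one follows from Stirling's formula and from $\log\xi\le\xi-1-(\xi-1)^2/4$ on $(0,2]$. The third one follows from the second by Markov's inequality, with $b=1/3$ and $b=-1$.

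\subsection{Zeros}

\begin{theo}\label{zero}
There is a constant $c_r>0$, depending only on $r$, such that $S(t)\ne0$ for $|t|\le c_r/\eta$. In this disc we have
\[\log S(t)=\sum_{j\ge1}a_jt^j,\qquad |a_j|\le n\,(\eta/c_r)^j.\]
\end{theo}
\begin{proof}
Assume $\ep$ small. By \eqref{SZ} and \eqref{euler}, for $\mathrm{Re}\,\om>0$ we have
\begin{equation}\label{int}
S(t)=\om^{d(n+1)}\int Z\Big(\frac1{\om^d\xi_1\cdots\xi_d}\Big)\,e^{n(1-\om)(\xi_1+\cdots+\xi_d)}\,dF(\xi),
\end{equation}
where $dF=\prod_if(\xi_i)\,d\xi_i$. We choose $\om$ and then split this integral into two parts.

\textit{(i) Choice of $\om$.} For $|\om-1|\le1/2$ we have $|\om^{-d}|\le V/2$. So Cauchy's estimate gives $|\om^{-d}\Phi'(\om^{-d})|\le C\ep n$. By Rouch\'e's theorem the equation
\[n(1-\om)=\om^{-d}\Phi'(\om^{-d})\]
has a root in this disc. We fix such a root. It satisfies $\delta:=|\om-1|\le C\ep\le1/4$.

The function
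\[\Psi(\xi)=\Phi\Big(\frac1{\om^d\xi_1\cdots\xi_d}\Big)+n(1-\om)(\xi_1+\cdots+\xi_d)\]
is holomorphic in the polydisc $|\xi_i-1|\le1/2$, since $4^d<V$. It is bounded there by $C\ep n$. By the choice of $\om$, its gradient vanishes at $\mathbf1=(1,\ldots,1)$. Schwarz's lemma, applied on the complex lines through $\mathbf1$, gives in this polydisc
\begin{equation}\label{quad}
|\Psi(\xi)-\Psi(\mathbf1)|\le C\ep n\,|\xi-\mathbf1|^2,
\end{equation}
where $|\cdot|$ is the Euclidean norm.

\textit{(ii) Main part.} On the cube $D=[1/2,3/2]^d$ the integrand of \eqref{int} is $e^\Psi$. Using \eqref{f1}, \eqref{quad} and $|e^z-1|\le|z|e^{|z|}$, we get for $\ep$ small
\[\int_D\big|e^{\Psi-\Psi(\mathbf1)}-1\big|\,dF\le
C\ep\,n^{1+d/2}\int_{\mathbf R^d}|\xi-\mathbf1|^2e^{-n|\xi-\mathbf1|^2/8}\,d\xi\le C\ep.\]
By \eqref{f3} the complement of $D$ has $F$-measure at most $2de^{-n/11}$. Hence
\[\Big|\int_De^{\Psi-\Psi(\mathbf1)}\,dF-1\Big|\le C\ep+Ce^{-n/11}.\]

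\textit{(iii) Remainder.} By Proposition~\ref{gas} (ii) and $|\om|\ge1/2$, the integrand of \eqref{int} is everywhere at most
\[e^{C\ep n}\Big(1+\prod_{i=1}^d\Big(\frac2{15\xi_i}\Big)^n\Big)\,e^{\delta n(\xi_1+\cdots+\xi_d)}\]
in modulus. The Cauchy-Schwarz inequality, \eqref{f2} and \eqref{f3} give
\[\int_{\xi\notin D}e^{\delta n(\xi_1+\cdots+\xi_d)}\,dF\le(1-2\delta)^{-d(n+1)/2}\,\big(2de^{-n/11}\big)^{1/2}.\]
For the other term we have
\[\int_0^\infty\Big(\frac2{15\xi}\Big)^ne^{\delta n\xi}f(\xi)\,d\xi=\Big(\frac2{15}\Big)^n\frac{n^n}{n!\,(1-\delta)}\le2e^{-n}.\]
Since $|\Psi(\mathbf1)|\le C\ep n$, the integral outside $D$, divided by $e^{\Psi(\mathbf1)}$, is at most $Ce^{C\ep n-n/22}$ in modulus.

\textit{(iv) Conclusion.} For $\ep$ small we have obtained
\[\big|\om^{-d(n+1)}e^{-\Psi(\mathbf1)}S(t)-1\big|\le C\ep+Ce^{-n/30}.\]
Therefore $S(t)\ne0$ if $\ep$ is small and $n\ge n_0$, for some $n_0$ depending only on $r$. If $n<n_0$, then \eqref{crude} gives $S(t)\ne0$ as soon as $41^r\ep n_0\le1$. This proves the first assertion, and we may assume $c_r\le41^{-r}$.

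By \eqref{crude} the real part of $\log S(t)$ is then at most $M=n/2$ in the disc of radius $R=c_r/\eta$. As $\log S(0)=0$, Carath\'eodory's inequality gives $|a_j|\le2M/R^j$.
\end{proof}

\section{Kronecker coefficients}

In this section we put
\[\eta=\frac{h_\la h_\mu h_\nu}{n^2},\qquad c=\frac12\min(c_3,c_4).\]
We have always $\eta\ge n^{-1/2}$. We have made no attempt to optimize $c$, and the value given by our proof is very small.

\subsection{Positivity}

\begin{theo}\label{main}
Let $\la,\mu,\nu$ be partitions of $n$ with $h_\la h_\mu h_\nu\le cn^2$. Then $g(\la,\mu,\nu)>0$. More precisely, for any $m\ge0$ we have
\[g(\la,\mu,\nu)=\frac{\dim\la\,\dim\mu\,\dim\nu}{n!}\,\exp(a_1+\cdots+a_m+R_m),\]
where the $a_j$ are the Taylor coefficients of $\log S(t)$, and $|R_m|\le2n\,(\eta/c_3)^{m+1}$.
\end{theo}
\begin{proof}
Take $r=3$ in Theorem~\ref{zero}. We have $n!\,g(\la,\mu,\nu)=\dim\la\,\dim\mu\,\dim\nu\cdot S(1)$. The real polynomial $S$ equals $1$ at $0$ and has no zero in $[0,1]$. So $S(1)>0$ and $\log S(1)=\sum_ja_j$. The bound on $R_m$ is the sum of a geometric series with ratio at most $1/2$.
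\end{proof}

\noindent\textit{Remarks: (i)} The hypothesis is sharp up to the constant. Let $\mu$ be the rectangle with $k$ rows of length $k^2+1$, and $\la=\mu'$. If $X$ and $Y$ are alphabets with $k$ letters, we have $s_\la(XY)=0$, because $l(\la)>k^2$. The expansion of $s_\la(XY)$ in products of Schur functions of $X$ and $Y$ then shows that $g(\la,\mu,\mu)=0$. On the other hand $\eta=(k^2+k)^3/(k^3+k)^2$ tends to $1$.

\noindent\textit{(ii)} If $\eta\le n^{-\gamma}$ for a fixed $\gamma>0$, any fixed $m\ge1/\gamma$ gives an asymptotic equivalent of $g(\la,\mu,\nu)$. It involves only the dimensions and the central characters $\ta_\rho$ with $\|\rho\|\le m$.

\begin{coro}\label{cover}
(i) If $h_\la,h_\mu\le B\sqrt n$, the product $\chi^\la\chi^\mu$ contains every $\chi^\nu$ with $h_\nu\le cn/B^2$.

(ii) If $h_\la h_\mu h_\nu\le cn^2$, the product $\chi^\la\chi^\mu\chi^\nu$ contains every irreducible character of $S_n$.
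\end{coro}
\begin{proof}
Part (i) is a case of Theorem~\ref{main}. For (ii), take any $\kappa\vdash n$ and apply Theorem~\ref{zero} with $r=4$ to $\la,\mu,\nu,\kappa$. Since $h_\kappa\le n$, we have $h_\la h_\mu h_\nu h_\kappa/n^3\le c$. As above $S(1)>0$, and the multiplicity of $\chi^\kappa$ is a positive multiple of $S(1)$.
\end{proof}

The conclusion of (ii) was known for the cube of the staircase~\cite{HR}, and for products of a large constant number of random factors~\cite{Se}. Part (i) does not reach the partitions $\nu$ with $h_\nu$ close to $n$. So it does not give the whole tensor square of the staircase, which is the subject of Saxl's conjecture.

\subsection{Leading terms}

\begin{theo}\label{lead}
If $h_\la h_\mu h_\nu\le cn^2$, we have
\[g(\la,\mu,\nu)=\frac{\dim\la\,\dim\mu\,\dim\nu}{n!}\,
\exp\Big(\frac{\sqrt n}{2}\,x_\la x_\mu x_\nu+Q+O(n\eta^3)\Big),\]
with an absolute implied constant, where
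\begin{align*}
Q&=\frac13\,y_\la y_\mu y_\nu+x_\la^2x_\mu^2x_\nu^2-\frac14\,W,\\
W&=(2y_\la+1)x_\mu^2x_\nu^2+(2y_\mu+1)x_\la^2x_\nu^2+(2y_\nu+1)x_\la^2x_\mu^2.
\end{align*}
\end{theo}
\begin{proof}
The hypothesis forces $n\ge4$. Write $S(t)=1+S_1t+S_2t^2+\cdots$, so that $a_1=S_1$ and $a_2=S_2-S_1^2/2$. By \eqref{SZ} we have
\[S_1=\frac{4}{(n)_2^2}\,\ta^\la_2\ta^\mu_2\ta^\nu_2,\qquad
S_2=\frac{9}{(n)_3^2}\,\ta^\la_3\ta^\mu_3\ta^\nu_3+\frac{64}{(n)_4^2}\,\ta^\la_{22}\ta^\mu_{22}\ta^\nu_{22}.\]
We substitute \eqref{small} and put $X=x_\la x_\mu x_\nu$. By \eqref{xy}, the quantities $x_\la^2$, $y_\la$ and $1$ are all $O(h_\la^2/n)$. Hence any product of three of them, one for each partition, is $O(n\eta^2)$. We obtain
\begin{align*}
S_1&=\frac{\sqrt n}{2}\,X\Big(1-\frac1n\Big)^{-2}=\frac{\sqrt n}{2}\,X+O(\eta),\\
\frac{S_1^2}{2}&=\frac n8\Big(1+\frac4n\Big)X^2+O(\eta^2),\\
S_2&=\frac13\,y_\la y_\mu y_\nu+\frac n8\Big(1+\frac{12}n\Big)X^2-\frac14\,W+O(\eta^2).
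\end{align*}
Thus $a_2=Q+O(\eta^2)$. Since $n\eta^2\ge1$ and $\eta\le1$, all these errors are $O(n\eta^3)$. We conclude by Theorem~\ref{main} with $m=2$.
\end{proof}

The error term tends to $0$ when $h_\la h_\mu h_\nu=o(n^{5/3})$. For balanced partitions it is $O(n^{-1/2})$, and $x_\la$, $y_\la$ and $Q$ are bounded.

\subsection{Examples}

\begin{coro}
For balanced $\la,\mu,\nu$ we have $g(\la,\mu,\nu)=\sqrt{n!}\,e^{-O(n)}$. Moreover, as $k\to\infty$,
\begin{align*}
g(\la,\la,\la)&\sim e^{-1/24}\,(\dim\la)^3/n!&&\textrm{for}\quad\la=(k,k-1,\ldots,1),\\
g(\la,\la,\la)&\sim e^{-1/3}\,(\dim\la)^3/n!&&\textrm{for}\quad\la=(k^k).
\end{align*}
\end{coro}
\begin{proof}
The first assertion follows from Theorem~\ref{lead} and $n!/h_\la^n\le\dim\la\le\sqrt{n!}$. For a self-conjugate $\la$ we have $x_\la=0$, hence $Q=y_\la^3/3$. For the staircase $p_2(A_\la)\sim k^4/12\sim n^2/3$, so $y_\la\to-1/2$. For the square $p_2(A_\la)\sim n^2/6$, so $y_\la\to-1$.
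\end{proof}

For the staircases with $k=3,4,5$, the known values of $g(\la,\la,\la)$ are $5$, $117$ and $18269$. Their ratios to $(\dim\la)^3/n!$ are about $0.879$, $0.937$ and $0.951$, to be compared with $e^{-1/24}\approx0.959$.

\begin{coro}
(i) If $\la,\mu,\nu$ have dimensions $\sqrt{n!}\,e^{-O(\sqrt n)}$, then $g(\la,\mu,\nu)=\sqrt{n!}\,e^{-O(\sqrt n)}$.

(ii) If $\la,\mu,\nu$ are independent and follow the Plancherel measure, then the ratio $n!\,g(\la,\mu,\nu)/(\dim\la\,\dim\mu\,\dim\nu)$ tends to $1$ in probability.

(iii) The proportion of triples of partitions of $n$ with $g(\la,\mu,\nu)>0$ tends to $1$.
\end{coro}
\begin{proof}
By the Robinson-Schensted correspondence, the Plancherel measure of the set $\{\la_1\ge k\}$ is at most $\binom nk/k!\le(e^2n/k^2)^k$. This is at most $e^{-2k}$ for $k\ge e^2\sqrt n$, and the same holds for $\la'_1$.

In case (i) each partition has Plancherel measure $e^{-O(\sqrt n)}$. So it is balanced, and Theorem~\ref{lead} applies.

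In case (ii) the three largest hook lengths are $O(\sqrt n)$ with probability tending to $1$. By orthogonality of characters, the mean of $(\ta^\la_\rho)^2$ is $n!/z_\rho$. Then \eqref{small} shows that $x_\la^2$ and $y_\la^2$ have mean $O(1/n)$. Hence the exponent in Theorem~\ref{lead} tends to $0$ in probability.

Finally $h_\la=O(\sqrt n\log n)$ for almost all partitions of $n$, by a theorem of Erd\H{o}s and Lehner~\cite{EL}. This gives (iii).
\end{proof}

\section{Extension to Jack polynomials}

Let $\al>0$ and let $J_\la=\sum_\rho\ta^\la_\rho(\al)\,p_\rho$ be the Jack polynomial in its integral form~\cite[Section VI.10]{Ma}. Put
\[h_\la(\al)=\al(\la_1-1)+\la'_1,\qquad
g_\al(\la,\mu,\nu)=\sum_{\rho\vdash n}\big(\al^{l(\rho)}z_\rho\big)^2\,\ta^\la_\rho(\al)\,\ta^\mu_\rho(\al)\,\ta^\nu_\rho(\al).\]
For $\al=1$ these are $h_\la$ and $H_\la H_\mu H_\nu\,g(\la,\mu,\nu)$.

\begin{theo}
For any $\al>0$ and any partitions $\la,\rho$ of $n$ we have
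\[|\ta^\la_\rho(\al)|\le\frac{n!}{z_\rho}\Big(\frac{41\,h_\la(\al)}{n}\Big)^{\|\rho\|}.\]
If $h_\la(\al)h_\mu(\al)h_\nu(\al)\le c\,\al^2n^2$, then $g_\al(\la,\mu,\nu)>0$.
\end{theo}
\begin{proof}
In full generality, the formula of Knop and Sahi is Theorem~\ref{KS} with $J_\la$ in place of $H_\la s_\la$, and $\al(a(s)+1)+l(s)+1$ in place of $h(s)+1$. So Proposition~\ref{forest} holds with $w(s,s^-)=\al(a(s)+1)+l(s)$. Outside the first column this weight is at most $h_\la(\al)$. Hence \eqref{degree} and Proposition~\ref{trees} hold with $h_\la(\al)$ in place of $h_\la$.

Define $\hchi^\la$ from $\ta^\la(\al)$ by \eqref{central}. The proofs of Theorems~\ref{char} and~\ref{zero} use no property of $\hchi^\la$ other than these two propositions, so both theorems remain true. The first one is the announced bound. The second one gives $S(\al^{-2})>0$, and we have $g_\al(\la,\mu,\nu)=(n!)^2\al^{2n}S(\al^{-2})$.
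\end{proof}

\section{Appendix}

The following criterion goes back to Gruber and Kunz~\cite{GK}. The inductive proof is in the manner of Dobrushin~\cite{Do}.

\begin{lem}
Let $E$ be a finite set, with a complex weight $\zeta(P)$ for each nonempty $P\subset E$. For $U\subset E$ put $\Xi_U=\sum_{\mathcal P}\prod_{P\in\mathcal P}\zeta(P)$, summed over the sets $\mathcal P$ of pairwise disjoint nonempty subsets of $U$. Assume that
\[\sum_{P\ni s}2^{|P|}|\zeta(P)|\le\beta\le\frac12\qquad\textrm{for all } s\in E.\]
Then no $\Xi_U$ vanishes, and $|\Xi_U/\Xi_{U\setminus\{s\}}-1|\le\beta$ for all $s\in U$.
\end{lem}
\begin{proof}
We argue by induction on $|U|$, starting from $\Xi_\emptyset=1$. According to whether $s$ is covered or not, we have
\[\Xi_U=\Xi_{U\setminus\{s\}}+\sum_{s\in P\subset U}\zeta(P)\,\Xi_{U\setminus P}.\]
We pass from $U\setminus\{s\}$ to $U\setminus P$ by removing $|P|-1$ points. By the inductive hypothesis each removal multiplies $|\Xi|$ by at most $2$. Hence
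\[|\Xi_U-\Xi_{U\setminus\{s\}}|\le|\Xi_{U\setminus\{s\}}|\sum_{P\ni s}2^{|P|-1}|\zeta(P)|\le\beta\,|\Xi_{U\setminus\{s\}}|.\qedhere\]
\end{proof}

\end{document}
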